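\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Finite time blowup for supercritical Schr\"odinger maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Schr\"odinger maps on $\R^d$ can blow up in finite time from smooth data of finite energy in the energy supercritical regime. The result covers the round sphere $\Sp^2$, i.e., the Landau--Lifshitz equation, for all sufficiently large $d$, the hyperbolic plane for $3\le d\le 9$, and a complex projective space for each $d\geq 3$, namely $\CP^3$ when $d=3$. The blowup is self-similar up to isometries of the target.
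\end{abstract}

\maketitle

\section{Introduction}

Let $\mc N$ be a K\"ahler manifold with complex structure $J$. A map $u:I\times\R^d\to\mc N$ is a \emph{Schr\"odinger map} if
\begin{equation}\label{SM}
\partial_tu=J(u)\sum_{j=1}^d D_j\partial_ju,
\end{equation}
where $D$ is the pullback of the Levi-Civita connection. For $\mc N=\Sp^2$ this is the Landau--Lifshitz equation $\partial_tu=u\times\Delta u$ of the Heisenberg ferromagnet. The flow conserves
\[
E[u](t)=\frac12\int_{\R^d}|\nabla u(t,x)|^2\,dx
\]
and commutes with the rescaling $u_\lambda(t,x)=u(t/\lambda^2,x/\lambda)$, which multiplies $E$ by $\lambda^{d-2}$. Thus $d=2$ is the energy critical dimension and all $d\geq3$ are supercritical.

Whether smooth solutions break down is a basic question about Eq.~\eqref{SM}, see e.g.~\cite{Din02}. For $d=2$ and $\mc N=\Sp^2$ they do \cite{MRR13,Per14}. For wave maps and the harmonic map heat flow, supercritical blowup has been known since the 1980s. For Schr\"odinger maps on $\R^d$ with $d\geq3$, however, we know of no earlier example of blowup from smooth data of finite energy, for any target. This paper provides such examples for the three standard targets.

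\subsection{The main results}
We treat the following cases.
\begin{itemize}
\item[(S)] $\mc N=\Sp^2$ is the round sphere and $d\geq d_0$, where $d_0$ is an absolute constant.
\item[(H)] $\mc N=\Hy^2$ is the hyperbolic plane and $3\le d\le9$.
\item[(P)] $\mc N=\CP^N$ with the Fubini--Study metric and $d\geq3$. Here $N=d$ for $d\le6$, and $N=N(d)$ is specified in Section \ref{Sec:Sim} for $d\geq7$.
\end{itemize}
We place the blowup time at $t=0$. The first theorem provides self-similar solutions which become singular at a single point.

\begin{theorem}\label{Th:Profile}
In each of the cases \textup{(S)}, \textup{(H)}, \textup{(P)} there are a smooth nonconstant map $U:\R^d\to\mc N$ with $|\nabla U(x)|\lesssim(1+|x|)^{-1}$ and a one-parameter group $(R_s)_{s\in\R}$ of holomorphic isometries of $\mc N$ such that
\[
u_*(t,x)=R_{\log(-t)}\,U\Big(\frac{x}{\sqrt{-t}}\Big)
\]
solves Eq.~\eqref{SM} for $t<0$. Away from $x=0$, the map $u_*$ is smooth up to $t=0$.
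\end{theorem}

For $p\in\mc N$ let $H^\infty_p$ be the set of smooth maps $u:\R^d\to\mc N$ which tend to $p$ at infinity and which, in a chart centered at $p$, belong to every $H^k$ outside a large ball. Such maps have finite energy.

\begin{theorem}\label{Th:Blowup}
In each of the cases \textup{(S)}, \textup{(H)}, \textup{(P)} there are $T>0$, $p\in\mc N$ and a smooth solution $u:[-T,0)\times\R^d\to\mc N$ of Eq.~\eqref{SM} such that $u(t,\cdot)\in H_p^\infty$ for all $t$ and
\[
\lim_{t\to0^-}\sqrt{-t}\,\|\nabla u(t,\cdot)\|_{L^\infty}=\|\nabla U\|_{L^\infty}>0 .
\]
Moreover, $R_{-\log(-t)}\,u(t,\sqrt{-t}\,\cdot)\to U$ in $C^\infty_{\mathrm{loc}}(\R^d)$ as $t\to0^-$. The same holds with the torus $\mathbb T^d$ in place of $\R^d$.
\end{theorem}

\begin{remark}[Other targets and domains]
Composition with a totally geodesic holomorphic immersion preserves Eq.~\eqref{SM}. Hence on $\R^3$ there is blowup for every closed hyperbolic surface, every Hermitian symmetric space of noncompact type and every $\CP^N$ with $N\geq3$. By adding dummy variables, the same targets admit blowup on $\mathbb T^d$ for all $d\geq3$. In particular, negative curvature does not prevent singularities, in contrast to the heat flow \cite{ES64}.
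\end{remark}

\begin{remark}[What is not proved]
We do not compute $d_0$, and the case of the round $\Sp^2$ in low dimensions, such as $d=3$, remains open. We make no claim about stability.
\end{remark}

\subsection{Blowup for Schr\"odinger maps - Known results}
Local existence for smooth data is due to Sulem, Sulem and Bardos \cite{SSB86} for $\Sp^2$, and to Ding and Wang \cite{DW01} and McGahagan \cite{McG07} for K\"ahler targets. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT11} proved global regularity for $\Sp^2$-valued data that are small in the critical Sobolev space, for all $d\geq2$. In two dimensions, equivariant blowup by concentration of a harmonic map was constructed by Merle, Rapha\"el and Rodnianski \cite{MRR13} and by Perelman \cite{Per14}. Viewed as maps on $\R^d$, $d\geq3$, these solutions have infinite energy. On the other hand, radial maps from $\R^2$ into $\Sp^2$ \cite{GK11} and equivariant maps from $\R^2$ into $\Hy^2$ \cite{BIKT16} are global.

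Closest to our work are the self-similar solutions of Ding, Tang and Zeng \cite{DTZ09} and of Germain, Shatah and Zeng \cite{GSZ10}. They are equivariant maps $\C^n\to\CP^n$ which form a singularity but have infinite energy. With Gilbert damping the Landau--Lifshitz equation becomes parabolic, and blowup in dimensions three and four was shown in \cite{DW07}. For the related problem of blowup in supercritical nonlinear Schr\"odinger equations we refer to \cite{BMR21,DS24} in the focusing case and to \cite{MRRS22,OAI26} in the defocusing case.

\subsection{Reformulation of the problem and outline of the proof}
In similarity variables, $U$ is described by a complex second order ODE. Its solutions typically have a tail that oscillates like $e^{-i|x|^2/4}$. We need a profile without this tail. This is one complex condition on two real parameters, namely the size of the profile at the origin and the speed of the group $R_s$.

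\subsubsection{Existence of profiles}
Our construction is perturbative, like that of Donninger, Sch\"orkhuber and Wittenstein \cite{DSW25}. They obtain blowup profiles for wave maps that are not known in closed form by perturbing an explicit profile, using that the linearization in similarity variables is invertible. Their small parameter deforms the target. Our targets are fixed and no smooth explicit profile is available, so we perturb singular ones. In case (H), with $\Hy^2=\{\Re z>0\}$, we start from the explicit solution
\begin{equation}\label{explicit}
z(t,x)=\tfrac14|x|^2+i\,\tfrac{d-2}{2}\,t,
\end{equation}
and in case (P) from a homogeneous harmonic map. The small parameter is the size of a smooth core that replaces the singularity, and the required invertibility is read off from hypergeometric functions. Desingularization by a core that spirals into a singular solution is familiar from heat and wave equations \cite{BQ89,Biz00,BB11,CRS19}. In case (H) the core solves the Gelfand equation, and $3\le d\le9$ is the range found by Joseph and Lundgren \cite{JL73}.

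In case (S) the small parameter is of order $d^{-1/3}$. The profile passes from one pole of $\Sp^2$ to the other in a thin front, modeled on a critically damped pendulum. Beyond the front, the linearized equation reduces to Airy's equation, and the tail disappears when the front sits at a simple zero of an Airy function. That a critical front acts as a Dirichlet condition on its linear tail is well known for Fisher--KPP equations \cite{BD97,GKSV23}.

\subsubsection{Solutions of finite energy}
Since $u_*$ is smooth up to $t=0$ away from the origin, it can be cut off with an error that vanishes to infinite order at $t=0$. We remove this error by solving backward from the blowup time, in the spirit of Merle \cite{Mer90} and Bourgain and Wang \cite{BW97}. The energy estimates lose only powers of $|t|$, so no spectral information is needed.

\subsection{Notation}
Throughout, $\gamma=\frac{d-2}2$ and $\vt=y\frac{d}{dy}$. Since $\vt$ is scale invariant, we use the same symbol for rescaled variables. For $y_0>0$ we put
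\[
\Sigma(y_0)=\{y_0+re^{i\phi}:r\geq0,\ |\phi|\le\tfrac\pi4\}.
\]
A function on $\Sigma(y_0)$ is called holomorphic if it is continuous and holomorphic in the interior, and $g^*(y)=\overline{g(\bar y)}$. The integral $\int_y^\infty$ is taken along the ray $y+e^{i\pi/4}[0,\infty)$, which stays in $\Sigma(y_0)$. We repeatedly use the Poincar\'e--Miranda theorem: a continuous complex function on a rectangle has a zero if its real part has opposite signs on one pair of opposite sides and its imaginary part has opposite signs on the other pair.

\section{Similarity variables and analytic setup}\label{Sec:Sim}

\subsection{The profile equation}
In a holomorphic chart with Christoffel symbols $\mc C$, Eq.~\eqref{SM} reads
\begin{equation}\label{chart}
i\partial_tz+\Delta z+\sum_j\mc C(z)(\partial_jz,\partial_jz)=0 .
\end{equation}
In the affine chart $\C^N$ of $\CP^N$, which includes $\Sp^2=\CP^1$, we have $\mc C(z)(v,v)=-2(\bar z\cdot v)v/(1+|z|^2)$. In the half-plane $\{\Re z>0\}$ we have $\mc C(z)(v,v)=-v^2/\Re z$.

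In the cases (S) and (H) let $Y=1$ and $m=0$. In case (P) let $Y:\Sp^{d-1}\to\Sp^{N-1}\subset\R^N$ be a map whose components are spherical harmonics of degree $\ell\geq1$, where
\[
m:=\ell(\ell+d-2)>\gamma^2 .
\]
For $d\le6$ we take the identity map. For $d\geq7$ we take $\ell$ large and a multiple of a real orthonormal basis of the harmonics of degree $\ell$. This defines $N(d)$. We insert
\[
z(t,x)=(-t)^\alpha f(y)\,Y\Big(\frac x{|x|}\Big),\qquad y=\frac{|x|^2}{-4t},
\]
with $\alpha\in\R$ in case (H) and $\alpha\in i\R$ otherwise, so that $R_sz=e^{\alpha s}z$ is an isometry. Then Eq.~\eqref{chart} becomes
\begin{equation}\label{ODE}
\vt(\vt+\gamma)f+iy(\vt-\alpha)f-\frac m4f+c(f)(\vt f)^2=0,
\end{equation}
where $c(f)=-2/(f+\bar f)$ in case (H) and $c(f)=-2\bar f/(1+f\bar f)$ otherwise. In the latter cases, $1/f$ solves Eq.~\eqref{ODE} with $(\alpha,m)$ replaced by $(-\alpha,-m)$.

\begin{definition}
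A solution $f$ of Eq.~\eqref{ODE} on $(0,\infty)$ is \emph{admissible} if $f(|x|^2/4)Y(x/|x|)$ extends to a smooth nonconstant map from $\R^d$ into the chart and the following holds on $[1,\infty)$. In the cases (S) and (P), $\vt^jf$ is bounded for every $j\geq0$. In case (H), $\sup|\arg f|<\frac\pi2$ and $\vt^j\log f$ is bounded for every $j\geq1$.
\end{definition}

\subsection{Solutions near the origin and near infinity}

\begin{lemma}\label{Le:origin}
Let $n\geq3$ be an integer and let $\mc G$ be smooth, possibly depending on parameters. For given $\varphi(0)\in\R^l$, the system
\[
\vt(\vt+\tfrac n2-1)\varphi=y\,\mc G(y,\varphi,\vt\varphi,y^{-1}\vt\varphi\otimes\vt\varphi)
\]
has a unique local solution such that $\varphi(|x|^2/4)$ is smooth near $x=0$. It depends continuously in $C^1$ on $\varphi(0)$ and on the parameters.
\end{lemma}

\begin{proof}
With $y=|x|^2/4$, $x\in\R^n$, the system has the form $\Delta\varphi=\tilde{\mc G}(x,\varphi,\nabla\varphi)$ with $\tilde{\mc G}$ smooth. For radial functions this means $\partial_r\varphi=r^{1-n}\int_0^rs^{n-1}\tilde{\mc G}\,ds$, which is solved by contraction in $C^1[0,r_0]$. Elliptic regularity gives smoothness.
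\end{proof}

For large $y$ we write $f=y^\alpha g$ and $P=y^2g'$. Since $y^\alpha c(y^\alpha g)=c(g)$, Eq.~\eqref{ODE} turns into
\begin{equation}\label{gP}
g'=y^{-2}P,\qquad P'+iP=\mc H(g,g^*,P/y),
\end{equation}
with the rational function
\[
\mc H(g,\bar g,q)=(1-2\alpha-\gamma)q-\big(\alpha(\alpha+\gamma)-\tfrac m4\big)g-c(g)(q+\alpha g)^2 .
\]

\begin{lemma}\label{Le:infinity}
Let $m\in\R$ and let $(g_\infty,\alpha)$ range over a compact set, with $g_\infty$ in the chart. If $K$ and then $y_0$ are chosen large, Eq.~\eqref{gP} has a unique holomorphic solution on $\Sigma(y_0)$ with $|P|\le K$ and $g\to g_\infty$. In the supremum norm, $P$ and $y(g-g_\infty)$ depend smoothly on $(g_\infty,\alpha)$. Every $\vt^jg$ is bounded on $[2y_0,\infty)$.
\end{lemma}

\begin{proof}
For bounded $P$ the problem is equivalent to
\[
g(y)=g_\infty-\int_y^\infty\frac{P(s)}{s^2}\,ds,\qquad P(y)=-\int_y^\infty e^{i(s-y)}\mc H\big(g(s),g^*(s),P(s)/s\big)\,ds .
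\]
The first formula gives $|g-g_\infty|\lesssim\|P\|_\infty/|y|$, and the kernel in the second has $L^1$ norm $\sqrt2$. Let $K\geq1+2\sup|\mc H(g_\infty,\bar g_\infty,0)|$. On the ball $\|P\|_\infty\le K$ the resulting map is smooth and has Lipschitz constant $O(1/y_0)$. For large $y_0$ it is therefore a uniform contraction of this ball. The last claim follows from Cauchy's estimates.
\end{proof}

\subsection{Passing from the core to the exterior}

\begin{lemma}\label{Le:passage}
Consider on $(0,y_0]$ the system
\[
\vt\mb x=(\mb A+y\mb B(y))\mb x+\mu\mb g+\mb N(y,\mb x,\mu).
\]
Here $\mb A$ is diagonalizable with spectrum in $\{\Re\le-\gamma/2\}$, $\mb B$ is bounded, $\mb g$ is constant, and $\mb N$ is smooth with $|\mb N|\lesssim|\mb x|^2+\mu^2$ for $|\mb x|,|\mu|\le1$. For small $\lambda>0$ let $|\mu|\lesssim\lambda^{\gamma/2}$, let $\mb x^\lambda$ be a solution, and let $\tilde{\mb x}^\lambda$ solve the system without $\mb N$, with $|\tilde{\mb x}^\lambda(y)|\lesssim(\lambda/y)^{\gamma/2}$. Suppose that
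\[
\lim_{L\to\infty}\limsup_{\lambda\to0}L^{\gamma/2}|\mb x^\lambda(\lambda L)-\tilde{\mb x}^\lambda(\lambda L)|=0 .
\]
Then $\mb x^\lambda$ extends up to $y_0$ for small $\lambda$, and $\mb x^\lambda(y_0)=\tilde{\mb x}^\lambda(y_0)+o(\lambda^{\gamma/2})$. The conclusion is uniform in further parameters if the hypotheses are.
\end{lemma}

\begin{proof}
By Gr\"onwall's inequality, the propagator of the homogeneous linear system from $y'$ to $y\geq y'$ is $O((y'/y)^{\gamma/2})$. Put $\Theta(y)=(y/\lambda)^{\gamma/2}|\mb x^\lambda-\tilde{\mb x}^\lambda|(y)$ and let $L$ be large. As long as $\Theta\le1$ on $[\lambda L,y]$, we have $|\mb N|\lesssim(\lambda/y')^\gamma$ at all points $y'$ of this interval. Duhamel's formula then gives
\[
\Theta(y)\lesssim\Theta(\lambda L)+\int_{\lambda L}^y\Big(\frac\lambda{y'}\Big)^{\gamma/2}\frac{dy'}{y'}\lesssim\Theta(\lambda L)+L^{-\gamma/2},
\]
with constants independent of $L$ and $\lambda$. The right-hand side is arbitrarily small if first $L$ is large and then $\lambda$ is small. A continuity argument finishes the proof.
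\end{proof}

\subsection{Known facts}
Suppose that a smooth autonomous planar system $\vt\mb x=\mb F(\mb x)$ has a stable focus at $0$, with eigenvalues $\kappa,\bar\kappa$ and eigenvector $\mb e$ for $\kappa$. By variation of constants, every nonconstant orbit tending to $0$ satisfies
\begin{equation}\label{focus}
\mb x(y)=\Re(\zeta y^\kappa\mb e)+O(y^{2\Re\kappa})\quad\text{as }y\to\infty,\qquad\text{for some }\zeta\in\C\setminus\{0\}.
\end{equation}
We also need two classical asymptotic formulas \cite[\S13.7, \S16.11]{DLMF}. Let $\delta>0$ and assume that no lower parameter is a nonpositive integer. As $z\to\infty$,
\begin{align}
{}_1F_1(a;b;z)&=\Gamma(b)\,e^zz^{a-b}\Big(\frac1{\Gamma(a)}+o(1)\Big),\label{1F1}\\
{}_2F_3(a_1,a_2;b_1,b_2,b_3;z)&=\frac{\prod_j\Gamma(b_j)}{2\sqrt\pi}\,e^{2\sqrt z}z^{\varsigma/2}\Big(\frac1{\Gamma(a_1)\Gamma(a_2)}+o(1)\Big),\label{2F3}
\end{align}
for $|\arg z|\le\frac\pi2-\delta$ and $|\arg z|\le\pi-\delta$, respectively, where $\varsigma=\frac12+\sum a_j-\sum b_j$.

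\section{Existence of profiles into $\Hy^2$ and $\CP^N$}

\subsection{The hyperbolic plane}
Let $3\le d\le9$, so that $0<\gamma<4$. With $f=A-iB$, $A>0$, Eq.~\eqref{ODE} reads
\begin{equation}\label{AB}
\begin{split}
\vt(\vt+\gamma)A&=-y(\vt-\alpha)B+\big((\vt A)^2-(\vt B)^2\big)/A,\\
\vt(\vt+\gamma)B&=y(\vt-\alpha)A+2\,\vt A\,\vt B/A .
\end{split}
\end{equation}
The quantities $X_1=yB/A$, $X_2=\vt A/A$ and $X_3=\vt B/(yA)$ determine $(f,\vt f)$ up to a positive factor. They satisfy
\begin{equation}\label{X}
\begin{split}
\vt X_1&=X_1(1-X_2)+y^2X_3,\\
\vt X_2&=\alpha X_1-\gamma X_2-y^2X_3(1+X_3),\\
\vt X_3&=(X_2-1-\gamma)X_3+X_2-\alpha .
\end{split}
\end{equation}
As long as $X$ exists, so does $f$, and $A$ stays positive. The solution \eqref{explicit} corresponds to $\alpha=1$ and $f=y-i\gamma$, that is, to the equilibrium $X_*=(\gamma,1,0)$. For $X=X_*+\mb x$ and $\alpha=1+\mu$, the linearized system is
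\begin{equation}\label{lin}
\vt x_1=-\gamma x_2+y^2x_3,\quad \vt x_2=x_1-\gamma x_2-y^2x_3+\gamma\mu,\quad \vt x_3=x_2-\gamma x_3-\mu .
\end{equation}
In terms of $v=x_3$ it is equivalent to $x_2=(\vt+\gamma)v+\mu$, $x_1=(\vt+\gamma)^2v+y^2v$ and
\begin{equation}\label{v}
Q(\vt)v+y^2(\vt+1)v=-\gamma\mu,\qquad Q(r)=(r+\gamma)(r^2+\gamma r+\gamma).
\end{equation}
The roots of $Q$ are the eigenvalues of \eqref{lin} at $y=0$. They are $r_1=-\gamma$, $r_2=\kappa$ and $r_3=\bar\kappa$, where $\kappa=-\frac\gamma2+i\nu$ and $\nu=\frac12\sqrt{4\gamma-\gamma^2}>0$.

Let $\mc S$ be the four-dimensional space of real solutions $(\mb x,\mu)$ of \eqref{lin}. We identify it with $\R^4$ by evaluation at a point $y_0$. We measure the oscillating tail by
\[
\Omega(v)=\lim y^{\gamma+1}e^{iy}v(y),\qquad y\to\infty\text{ along }y_0+e^{i\pi/4}[0,\infty).
\]

\begin{lemma}\label{Le:Omega}
The limit $\Omega$ exists on $\mc S$. There are a complex solution $\mb x_\kappa$ of \eqref{lin} with $\mu=0$ and a real solution $\mb x_0$ with $\mu=1$ which have the following properties.
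\begin{itemize}
\item[i)] Near $y=0$, $\mb x_0$ is bounded and $\mb x_\kappa=y^\kappa(\mb e+O(y^2))$, where $\mb e=((\kappa+\gamma)^2,\kappa+\gamma,1)$.
\item[ii)] The real linear map $\Omega_1:\C\to\C$, $\Omega_1(\zeta)=\Omega(\Re(\zeta\mb x_\kappa))$, is invertible, and $\Omega(\mb x_0)\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $r\in\{0,r_1,r_2,r_3\}$ put
\[
v_r=y^r\,{}_2F_3\Big(\frac{r+1}2,1;\ 1+\frac{r-r_1}2,1+\frac{r-r_2}2,1+\frac{r-r_3}2;\ -\frac{y^2}4\Big).
\]
The lower parameters are positive or not real. The coefficients $c_n$ of $y^{r+2n}$ obey $Q(r+2n+2)c_{n+1}=-(r+2n+1)c_n$, and hence $Q(\vt)v_r+y^2(\vt+1)v_r=Q(r)y^r$. Thus the $v_{r_j}$ form a fundamental system of \eqref{v} for $\mu=0$, and $-v_0/\gamma$ is a solution for $\mu=1$. Let $\mb x_\kappa$ and $\mb x_0$ correspond to $v_\kappa$ and $-v_0/\gamma$. Then i) holds.

By \eqref{2F3} with $\sqrt z=-iy/2$ and $\varsigma=-r-\gamma-1$, the limits exist and
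\[
\Omega(v_r)=C_r\,(-i/2)^{-r-\gamma-1},\qquad C_{\bar r}=\overline{C_r}.
\]
We have $C_r\neq0$ for $r\in\{0,\kappa,\bar\kappa\}$, since then $\frac{r+1}2$ is not a pole of $\Gamma$. In particular $\Omega(\mb x_0)\ne0$ and $|\Omega(v_{\bar\kappa})|=e^{\pi\nu}|\Omega(v_\kappa)|\neq0$. As the two moduli differ, $2\Omega_1(\zeta)=\zeta\,\Omega(v_\kappa)+\bar\zeta\,\Omega(v_{\bar\kappa})$ vanishes only for $\zeta=0$.
\end{proof}

\begin{proposition}\label{Prop:H}
In case \textup{(H)}, Eq.~\eqref{ODE} has an admissible solution for some $\alpha$ near $1$.
\end{proposition}

\begin{proof}
\emph{Exterior solutions.} We apply Lemma \ref{Le:infinity} with $g_\infty=1-i\sigma$ and $(\sigma,\alpha)\in\R^2$ near $(0,1)$. This fixes $y_0$. By uniqueness, the solution for $(\sigma,\alpha)=(0,1)$ is $g=1-i\gamma/y$, that is, $X=X_*$. In general
\[
\frac{X_1}y=\frac{i(g-g^*)}{g+g^*},\qquad X_3=\frac{i(\vt+\alpha)(g-g^*)}{y(g+g^*)} .
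\]
The derivatives of $(X,\alpha)$ with respect to $\sigma$ and $\alpha$ at $(0,1)$ belong to $\mc S$. They are linearly independent, because $\partial_\sigma X_1/y\to1$ at infinity. Their third components are bounded on $\Sigma(y_0)$, so they lie in $\ker\Omega$. By Lemma \ref{Le:Omega} this kernel is two-dimensional. Hence the points $(X(y_0),\alpha)$ form a surface through $(X_*,1)$ which is locally the zero set of a smooth map $\Psi:\R^4\to\C$ with $D\Psi(X_*,1)=\Omega$.

\emph{Interior solutions.} Put $y=\lambda\eta$, $A=\lambda\hat A(\eta)$ and $B=\gamma+\lambda^2\hat B(\eta)$. Then \eqref{AB} becomes
\begin{align*}
\vt(\vt+\gamma)\hat A&=\alpha\gamma\eta-\lambda^2\eta(\vt-\alpha)\hat B+\big((\vt\hat A)^2-\lambda^2(\vt\hat B)^2\big)/\hat A,\\
\vt(\vt+\gamma)\hat B&=\eta(\vt-\alpha)\hat A+2\,\vt\hat A\,\vt\hat B/\hat A .
\end{align*}
Take the solution from Lemma \ref{Le:origin} with $\hat A(0)=1$ and $\hat B(0)=0$. As $(\lambda,\alpha)\to(0,1)$,
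\[
X(\lambda\eta)=\Big(\frac{\eta(\gamma+\lambda^2\hat B)}{\hat A},\frac{\vt\hat A}{\hat A},\frac{\vt\hat B}{\eta\hat A}\Big)\longrightarrow X^0(\eta),
\]
where $X^0$ solves \eqref{X} with $\alpha=1$ and without the terms containing $y^2$. The convergence holds for small $\eta>0$, and hence wherever $X^0$ exists.

The pair $(X_1^0,X_2^0)$ is a nonconstant orbit of a planar system in $\{X_1>0\}$, along which
\[
\vt\big(X_1-\gamma\log X_1+\tfrac12(X_2-1)^2\big)=-\gamma(X_2-1)^2 .
\]
By LaSalle's principle, it exists for all $\eta>0$ and tends to the focus $(\gamma,1)$. We apply \eqref{focus} and then integrate the equation for $X_3^0$, which is linear. This gives
\[
X^0(\eta)=X_*+\Re(\zeta\eta^\kappa\mb e)+o(\eta^{-\gamma/2}),\qquad\zeta\neq0 .
\]
Let $\alpha=1+\mu$ with $\mu=\beta\lambda^{\gamma/2}$, where $\beta$ lies in a bounded interval. Lemma \ref{Le:passage} applies with $\tilde{\mb x}^\lambda=\Re(\zeta\lambda^{-\kappa}\mb x_\kappa)+\mu\mb x_0$. So the interior solution reaches $y_0$, and
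\[
\lambda^{-\gamma/2}\Psi(X(y_0),\alpha)=\Omega_1(\zeta\lambda^{-i\nu})+\beta\,\Omega(\mb x_0)+o(1)
\]
as $\lambda\to0$, uniformly in $\beta$.

\emph{Matching.} We apply $\Omega_1^{-1}$ and divide by $\Omega_1^{-1}\Omega(\mb x_0)\neq0$. The equation $\Psi=0$ takes the form
\[
\varrho\, e^{i(\phi_0-\nu\log\lambda)}+\beta+o(1)=0
\]
with constants $\varrho>0$ and $\phi_0\in\R$. The left-hand side is continuous in $(\lambda,\beta)$. For large integers $j$, the Poincar\'e--Miranda theorem gives a zero in the rectangle $|\beta|\le2\varrho$, $|\phi_0-\nu\log\lambda-2\pi j|\le\frac\pi2$. There the interior solution continues as a positive multiple of an exterior solution. It is admissible by Lemmas \ref{Le:origin} and \ref{Le:infinity}.
\end{proof}

\subsection{Complex projective space}

\begin{proposition}\label{Prop:P}
In case \textup{(P)}, Eq.~\eqref{ODE} has an admissible solution for some $\alpha=i\omega$, $\omega>0$.
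\end{proposition}

\begin{proof}
Let now $\nu=\frac12\sqrt{m-\gamma^2}$ and $\kappa_\pm=-\frac\gamma2\pm i\nu$. The function $w=1/f$ has to solve
\begin{equation}\label{w}
(\vt-\kappa_+)(\vt-\kappa_-)w+iy(\vt+i\omega)w=\frac{2\bar w(\vt w)^2}{1+|w|^2}.
\end{equation}
We perturb $w=0$, which represents the singular harmonic map $x\mapsto[0:Y(x/|x|)]$.

\emph{Linearization.} A fundamental system for the left-hand side of \eqref{w} is
\[
W_\pm=y^{\kappa_\pm}\,{}_1F_1(\kappa_\pm+i\omega;1\pm2i\nu;-iy).
\]
By \eqref{1F1}, $y^{\gamma+1-i\omega}e^{iy}W_\pm$ converges along rays of direction $e^{i\pi/4}$ to
\[
\Omega_\pm(\omega)=(-i)^{\kappa_\mp+i\omega-1}\frac{\Gamma(1\pm2i\nu)}{\Gamma(\kappa_\pm+i\omega)} .
\]
These functions are analytic in $\omega$, have no common zero, and satisfy
\[
\Big|\frac{\Omega_-}{\Omega_+}\Big|=e^{\pi\nu}\,\Big|\frac{\Gamma(-\frac\gamma2+i(\omega+\nu))}{\Gamma(-\frac\gamma2+i(\omega-\nu))}\Big| .
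\]
At $\omega=0$ this ratio is $e^{\pi\nu}>1$. Stirling's formula $|\Gamma(a+i\omega)|=\sqrt{2\pi}\,\omega^{a-1/2}e^{-\pi\omega/2}(1+O(\omega^{-2}))$ shows that it equals $1-(\gamma+1)\nu/\omega+O(\omega^{-2})<1$ for large $\omega$. So the real analytic function $|\Omega_-|^2-|\Omega_+|^2$ changes sign at some positive $\omega$. Around that point we fix a compact interval $I$ on which $\Omega_\pm\neq0$ and at whose endpoints $\log|\Omega_-/\Omega_+|$ has opposite signs.

\emph{Exterior solutions.} Lemma \ref{Le:infinity} gives solutions $w=y^{-i\omega}g$ on $[y_0,\infty)$ for $\omega\in I$ and $|g_\infty|\le1$, with $w=0$ for $g_\infty=0$. We describe Cauchy data at $y_0$ by their coefficients $(c_+,c_-)$ with respect to $W_\pm$. The derivative of $w$ with respect to $g_\infty$ at $0$ is injective. Its range consists of solutions of the linearized equation which are bounded on $\Sigma(y_0)$, so it is the complex line $\Omega_+c_++\Omega_-c_-=0$. By the inverse function theorem, the small exterior solutions form a smooth graph
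\[
c_-=\Psi(c_+,\omega)=-\frac{\Omega_+}{\Omega_-}\,c_++O(|c_+|^2).
\]

\emph{Interior solutions.} Put $y=\lambda\eta$ and $f=\eta^{\ell/2}\varphi(\eta)$ with $\varphi(0)=1$. The equation for $\varphi$ has the form of Lemma \ref{Le:origin} with $n=d+2\ell$, and it is smooth in $(\lambda,\omega)$ up to $\lambda=0$. For $\lambda=0$ the solution is $f=\tan\theta$, where
\[
\vt(\vt+\gamma)\theta=\tfrac m4\sin\theta\cos\theta .
\]
The quantity $(\vt\theta)^2+\frac m4\cos^2\theta$ decreases strictly from the value $\frac m4$. Hence $0<\theta<\pi$ for all $\eta>0$, and $\theta\to\frac\pi2$. By \eqref{focus}, $\cot\theta=\zeta\eta^{\kappa_+}+\bar\zeta\eta^{\kappa_-}+o(\eta^{-\gamma/2})$ with $\zeta\neq0$, and this relation may be differentiated once. By continuous dependence and Lemma \ref{Le:passage}, applied to $\mb x=(w,\vt w)$, the solution $w=1/f$ exists on $(0,y_0]$ for small $\lambda>0$, and its coefficients are
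\[
c_+=\zeta\lambda^{-\kappa_+}(1+o(1)),\qquad c_-=\bar\zeta\lambda^{-\kappa_-}(1+o(1)),
\]
uniformly in $\omega\in I$.

\emph{Matching.} We need $c_-/\Psi(c_+,\omega)=1$. Taking logarithms, it suffices to solve
\[
\log\Big(-\frac{\bar\zeta\,\Omega_-(\omega)}{\zeta\,\Omega_+(\omega)}\Big)+2i\nu\log\lambda+2\pi ij+o(1)=0
\]
for some integer $j$, with a fixed continuous branch of the logarithm on $I$. The Poincar\'e--Miranda theorem applies on the rectangle $\omega\in I$, $|\nu\log\lambda+\pi j|\le C$, if first $C$ and then $j$ is large. We obtain a solution $w$ on $(0,\infty)$ with $|w|\to|g_\infty|\neq0$.

It remains to show that $w$ has no zeros, so that $f$ stays in the chart. Eq.~\eqref{w} implies
\[
\vt\Big[y^\gamma\Big(\frac{\Im(\bar w\,\vt w)}{(1+|w|^2)^2}+\frac y2\frac{|w|^2}{1+|w|^2}\Big)\Big]=\frac{\gamma+1}2\,y^{\gamma+1}\frac{|w|^2}{1+|w|^2}.
\]
The square bracket tends to $0$ as $y\to0$, so it is positive for all $y>0$. It would vanish at a zero of $w$. Hence $f=1/w$ is admissible.
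\end{proof}

\section{Existence of profiles into the round sphere}

We turn to case (S). Let $\eps=(2/\gamma)^{1/3}$, which is small for large $d$. For a parameter $\beta>0$ we set
\[
\alpha=\frac{i}{\beta\eps^5},\qquad y=\frac{\beta s}\eps,\qquad b(s)=1+\frac{i\beta\eps^2s}2 .
\]
Then Eq.~\eqref{ODE} becomes
\begin{equation}\label{S}
(\eps^3\vt)^2f+2b\,\eps^3\vt f+sf=\frac{2\bar f(\eps^3\vt f)^2}{1+|f|^2},
\end{equation}
and the logarithmic derivative $H=\eps^3\vt f/f$ satisfies
\begin{equation}\label{Ric}
\eps^3\vt H=-s-2bH-H^2+\frac{2n}{1+n}H^2,\qquad n=|f|^2 .
\end{equation}
Near the turning point $s=1$ we write $s=1+\eps^2\xi$. The limiting equation there will be
\begin{equation}\label{Airy}
V''(\xi)+(\xi-i\beta)V(\xi)=0 .
\end{equation}
Its solutions that decay in the direction $e^{i\pi/4}$ are the multiples of $\mc A(\xi-i\beta)$, where $\mc A(z)=\operatorname{Ai}(e^{-i\pi/3}z)$. Let $-a<0$ be a zero of $\operatorname{Ai}$. Then $\mc A$ has a simple zero at
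\[
z_*=\xi_*-i\beta_*,\qquad\xi_*=-\tfrac12a,\qquad\beta_*=\tfrac{\sqrt3}2a .
\]
It is essential that $\beta_*$ is positive. From now on $\beta\in I=[\beta_*/2,2\beta_*]$.

\subsection{Exterior solutions}
We first need a version of Lemma \ref{Le:infinity} that is uniform in the dimension.

\begin{lemma}\label{Le:ext}
There is $L\geq1$ such that the following holds for small $\eps$ and $s_0=1+\eps^2L$. There is a continuous function $q_\eps(\beta,\tau)$ on $I\times[0,\exp(-\eps^{-1/2})]$ such that every solution of Eq.~\eqref{S} with
\[
|f(s_0)|^2=\tau>0,\qquad\eps^{-1}(H+b)(s_0)=q_\eps(\beta,\tau)
\]
exists on $[s_0,\infty)$, with $\vt^jf$ bounded for all $j\geq0$. Moreover, $\mc A(L-i\beta)\neq0$, and $q_\eps\to(\mc A'/\mc A)(L-i\beta)$ uniformly as $\eps\to0$.
\end{lemma}

\begin{proof}
We work on $\Sigma=\Sigma(s_0)$, where $|s-1|\geq\eps^2L$. We take $L$ large and then $\eps$ small. Implicit constants are independent of both.

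\emph{Step 1: an approximate solution.} Define $p$ as the principal square root in
\[
p^2=\frac{s-b^2}{s^2}=\frac{s-1}{s^2}+\frac{\beta^2\eps^4}4-\frac{i\beta\eps^2}s .
\]
For $\Im s\geq0$ we have $0\le\arg s\le\arg(s-1)\le\frac\pi4$, and symmetrically for $\Im s\le0$. So the first term has argument in $[-\frac\pi4,\frac\pi4]$. The last term is smaller than the first by a factor $O(\eps^2+1/L)$. With $k=sp$ it follows that
\begin{equation}\label{p}
|\arg p|\le\frac\pi6,\qquad|k|\simeq|s-1|^{1/2}+\eps^2|s|,\qquad\Big|p-\frac{\beta\eps^2}2\Big|\lesssim\frac1{\eps^2|s|}.
\end{equation}
The function $h=-b+ik=-1+is(p-\beta\eps^2/2)$ solves $h^2+2bh+s=0$. From \eqref{p}, and by differentiating this equation, we get
\begin{equation}\label{h}
|h|\lesssim\min\{|s|^{1/2},\eps^{-2}\},\qquad\vt h=\frac{h(h+2)}{2ik}.
\end{equation}
We claim that
\begin{equation}\label{neg}
\Re\int_{s_0}^s(h+h^*)\frac{ds'}{s'}\le0\qquad\text{on }\Sigma .
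\end{equation}
Indeed, $h+h^*=-2+2\beta\eps^2/(p+p^*)$, so \eqref{p} yields
\[
|h+h^*+2|\lesssim\eps+\eps^2|s|^{1/2},\qquad|h+h^*|\lesssim\eps^{-4}|s|^{-1}.
\]
Choose $c_0>0$ such that $|h+h^*+2|\le\frac12$ for $|s|\le c_0\eps^{-4}$. On the segment from $s_0$ to $s$ the argument of $ds'/s'$ lies in $[-\frac\pi4,\frac\pi4]$. Hence the real part of the integrand is at most $-\frac12|ds'|/|s'|$ while $|s'|\le c_0\eps^{-4}$. If the segment leaves this disc, the part inside contributes at most $-\frac12\log(c_0\eps^{-4}/2)$ and the part outside contributes $O(1/c_0)$. This proves \eqref{neg}.

\emph{Step 2: the fixed point problem.} We solve \eqref{Ric} on $\Sigma$ with $H=h+D$ and
\[
n(s)=\tau\exp\Big(\eps^{-3}\int_{s_0}^s(H+H^*)\frac{ds'}{s'}\Big).
\]
The equation for $D$ is
\[
\eps^3\vt D+2ikD=\mc F(D):=-\eps^3\vt h-D^2+\frac{2n}{1+n}H^2 .
\]
It holds if $D=\mc T\mc F(D)$, where
\[
\mc TF(s)=-\eps^{-3}\int_s^\infty\exp\Big(2i\eps^{-3}\int_s^{s'}p\Big)F(s')\frac{ds'}{s'} .
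\]
We use the norm $\|D\|=\sup_\Sigma|D|/\rho$ on holomorphic functions, with the weight
\[
\rho(s)=\eps^3\Big(\frac1{|s-1|}+\frac1{1+\eps^4|s|}\Big).
\]
Along the ray of integration $\rho$ is nonincreasing, and $\Re(2ipe^{i\pi/4})\le-\frac12|p|$ by \eqref{p}. Therefore $\|\mc TF\|\le2\|F/k\|$.

We estimate the three terms of $\mc F$ for $\|D\|\le C_0$. By \eqref{p} and \eqref{h}, treating $\eps^4|s|\le1$ and $\eps^4|s|\geq1$ separately, we have $\|\eps^3\vt h/k\|\le C_1$ with an absolute constant $C_1$. We put $C_0=4C_1$. Next, $\rho/|k|\lesssim L^{-3/2}+\eps^2$. So $D\mapsto D^2/k$ is small on the ball and has a small Lipschitz constant. Finally, $\eps^{-3}\int_{s_0}^s\rho\,|ds'|/|s'|\lesssim|\log\eps|$. Together with \eqref{neg} this gives $|n|\le\tau\eps^{-C}$, and the same type of bound holds for the Lipschitz constant of $D\mapsto n$. Since $|H|\lesssim\eps^{-2}$ and $\rho|k|\gtrsim\eps^5$, the last term and its Lipschitz constant are $O(\tau\eps^{-C'})=o(1)$.

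Thus $\mc T\mc F$ is a contraction of the ball $\|D\|\le C_0$. Its fixed point defines $H$, and we put $q_\eps(\beta,\tau)=\eps^{-1}(H+b)(s_0)$. For real $s$, the function $f=f(s_0)\exp(\eps^{-3}\int_{s_0}^sH\,ds'/s')$ satisfies $|f|^2=n\le1$ and solves Eq.~\eqref{S}. As $H$ is bounded on $\Sigma$, Cauchy's estimates show that all $\vt^jf$ are bounded. For fixed $\eps$, the fixed points are locally bounded and, by the equation, locally equicontinuous. Dominated convergence and uniqueness then show that $q_\eps$ is continuous.

\emph{Step 3: the limit.} On $\Sigma(L)$ consider $q(\xi)=\eps^{-1}(ik+D)(1+\eps^2\xi)$, so that $q(L)=q_\eps$. Locally uniformly as $\eps\to0$, we have $k^2/\eps^2=\xi-i\beta+o(1)$ and
\[
q'+q^2+\xi-i\beta=o(1),\qquad|q-i\sqrt{\xi-i\beta}|\le C_0/|\xi|+o(1).
\]
Take any sequence of parameters with $\eps\to0$. By the Arzel\`a--Ascoli theorem, $\beta$ and $q$ converge along a subsequence. For the limit, $\exp\int q$ is a solution of \eqref{Airy} without zeros in $\Sigma(L)$ which decays in the direction $e^{i\pi/4}$. So it is a multiple of $\mc A(\xi-i\beta)$, and the last claim follows.
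\end{proof}

\subsection{The front}
For $0<\sigma<1$ let $f$ be the solution of Eq.~\eqref{S} given by Lemma \ref{Le:origin} with $f(0)=1/\sigma$.

\begin{lemma}\label{Le:triangle}
Let $\eps$ be small. As long as $|f|\geq1$ and $0<s\le\frac54$, we have $-\frac34<\Re H<0$ and $|\Im H|\lesssim\eps^2$. In particular, $|f|$ has negative derivative there.
\end{lemma}

\begin{proof}
Write $-H=G_1+iG_2$, $b_2=\Im b=\beta\eps^2s/2$ and $\chi=\frac{n-1}{n+1}\in[0,1]$. By \eqref{Ric},
\begin{align*}
\eps^3\vt G_1&=s-2G_1+2b_2G_2-\chi(G_1^2-G_2^2),\\
\eps^3\vt G_2&=-2G_2-2b_2G_1-2\chi G_1G_2 .
\end{align*}
Since $-H=s/(2+\eps^3)+O(s^2)$ near $s=0$, the solution starts in the triangle $|G_2|<G_1<\frac34$. It cannot leave it. Indeed, on the side $G_1=\frac34$ we have $\eps^3\vt G_1\le-\frac14+O(\eps^2)<0$, and on the sides $G_1=\pm G_2$ we have $\eps^3\vt(G_1\mp G_2)\geq s-3b_2>0$. The second equation now gives $|G_2|\lesssim\eps^2$.
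\end{proof}

For $z=\xi_1-i\beta$ let $V_z$ be the solution of \eqref{Airy} with $V_z(\xi_1)=0$ and $V_z'(\xi_1)=1$. Since $V_{z_*}$ is a multiple of $\mc A(\,\cdot-i\beta_*)$, we have $V_z(L)\neq0$ on the square
\[
\mc Q_r=\{\xi_1-i\beta:|\xi_1-\xi_*|\le r,\ |\beta-\beta_*|\le r\},
\]
provided that $0<r<\min\{|\xi_*|,\beta_*/2\}$ is small.

\begin{lemma}\label{Le:front}
Suppose that $|f|$ first equals $1$ at $s_1=1+\eps^2\xi_1$, where $z=\xi_1-i\beta\in\mc Q_r$. For small $\eps$, the solution exists up to $s_0$, satisfies $0<|f(s_0)|^2\le\exp(-\eps^{-1/2})$, and
\[
\eps^{-1}(H+b)(s_0)=\frac{V_z'(L)}{V_z(L)}+o(1)\qquad\text{as }\eps\to0,\text{ uniformly in }\sigma\text{ and }\beta.
\]
\end{lemma}

\begin{proof}
We use the variable $x=\eps^{-3}\log(s/s_1)$, so that $\eps^3\vt=\partial_x$. The point $s_0$ corresponds to $x_0$ with $\eps x_0=L-\xi_1+o(1)$. After a rotation, $f=1$ at $x=0$. It suffices to argue along a sequence $\eps\to0$ for which $z$ converges and, by Lemma \ref{Le:triangle}, $f_x(0)\to-G$ with $G\in[0,\frac34]$.

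On $[0,x_0]$ both $b$ and $s$ equal $1+O(\eps^2)$. So on bounded intervals $f$ converges in $C^1$ to $f^0=\tan(\theta/2)$, where
\[
\theta''+2\theta'+\sin\theta=0,\qquad\theta(0)=\tfrac\pi2,\qquad\theta'(0)=-G .
\]
The energy $\frac12\theta'^2-\cos\theta$ is decreasing and initially less than $1$. Hence $|\theta|<\pi$ and $(\theta,\theta')\to0$. Thus $(f,f_x)$ is as small as we like at some fixed $x$, for all small $\eps$. The equation $f_{xx}+2f_x+f=0$ has the double exponent $-1$. So Gr\"onwall's inequality shows that $f$ exists on $[0,x_0]$, with
\[
|f|+|f_x|\lesssim e^{-3x/4}.
\]
This gives the upper bound for $|f(s_0)|$.

The function $W=f\exp\int_0^xb$ satisfies $W_x/W=H+b$ and
\[
W_{xx}+(s-b^2-b_x)W=\mc R,\qquad s-b^2-b_x=\eps^2(\xi_1+\eps x-i\beta+o(1)).
\]
Here $|\mc R|\lesssim e^{-5x/4}$, since $\Re b=1$, and $\mc R$ converges pointwise to
\[
\mc R^0=(e^xf^0)''=\frac{2e^xf^0(f^0_x)^2}{1+(f^0)^2}.
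\]
The function $e^xf^0$ has initial value $1$ and initial slope $1-G\geq\frac14$, and it is convex as long as it is positive. So it stays positive, and
\[
c_1:=1-G+\int_0^\infty\mc R^0\,dx\geq\tfrac14 .
\]
In the variable $\xi_1+\eps x$, the vector $(\eps W,W_x)$ solves a linear system whose coefficients converge to those of \eqref{Airy}. Its initial value tends to $(0,1-G)$, and the source $(0,\mc R/\eps)$ concentrates at the initial point. Duhamel's formula and dominated convergence yield
\[
(\eps W,W_x)(x_0)=c_1\,(V_z(L),V_z'(L))+o(1).
\]
Since $c_1V_z(L)$ is bounded away from zero, the remaining claims follow.
\end{proof}

\subsection{Matching}

\begin{proposition}\label{Prop:S}
There is $d_0$ such that in case \textup{(S)}, Eq.~\eqref{ODE} has an admissible solution for some $\alpha\in i\R$.
\end{proposition}

\begin{proof}
In the situation of Lemma \ref{Le:front} put
\[
\Xi=\eps^{-1}(H+b)(s_0)-q_\eps(\beta,|f(s_0)|^2).
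\]
If $\Xi=0$, then $f$ is admissible by Lemma \ref{Le:ext}. The Wronskian of two solutions of \eqref{Airy} is constant. Hence Lemmas \ref{Le:ext} and \ref{Le:front} give
\[
\Xi=\frac{\mc A(z)}{V_z(L)\,\mc A(L-i\beta)}+o(1)=c_*\big(z-z_*+\mc E\big),\qquad\mc E=O(r^2)+o(1),
\]
with a constant $c_*\neq0$. We fix $r$ so small that $|\mc E|\le r/4$ for all sufficiently small $\eps$. This determines $d_0$, and we now fix such an $\eps$.

For $(\sigma,\beta)\in(0,1)\times[\beta_*-r,\beta_*+r]$ let $\xi_1$ be the $\xi$-coordinate of the first point where $|f|=1$, truncated to the interval $[\xi_*-r,\xi_*+r]$. If there is no such point with $s\le\frac54$, we set $\xi_1=\xi_*+r$. By Lemma \ref{Le:triangle}, $\xi_1$ is continuous. For $\sigma$ close to $1$ we have $\xi_1=\xi_*-r$, since $|f|$ has negative derivative at $s=0$. For $\sigma$ close to $0$ we have $\xi_1=\xi_*+r$, since $1/f$ then stays close to the zero solution for $s\le\frac54$. Both statements are uniform in $\beta$.

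Let $\psi:\R\to[0,1]$ be continuous, with $\psi(\xi)=1$ for $|\xi-\xi_*|\le r/2$ and $\psi(\xi)=0$ for $|\xi-\xi_*|\geq3r/4$. With $z=\xi_1-i\beta$, the function $z-z_*+\psi(\xi_1)\mc E$ is well defined and continuous in $(\sigma,\beta)$. By the Poincar\'e--Miranda theorem it has a zero. At this zero $|z-z_*|\le r/4$, so $\psi=1$ and $\Xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Profile}]
Let $f$ be the admissible solution from Proposition \ref{Prop:H}, \ref{Prop:P} or \ref{Prop:S}, and put $U(x)=f(|x|^2/4)Y(x/|x|)$. In the cases (S) and (P), $u_*$ takes values in a closed ball $\mc K$ around $0$ in the affine chart. In case (H) we pass to the chart $\log z$. It identifies $\Hy^2$ with the strip $\{|\Im z|<\frac\pi2\}$ with metric $|dz|^2/\cos^2(\Im z)$. There $u_*=\alpha\log(-t)+\log f$ takes values in a narrower closed strip $\mc K$ around the real axis.

In all cases, $\mc K$ is convex and contains $0$, and there is $\delta_0\in(0,1]$ such that the metric, its inverse and all its derivatives are bounded on the $2\delta_0$-neighborhood of $\mc K$. Admissibility gives
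\begin{equation}\label{symbol}
|\nabla^ju_*(t,x)|\lesssim_j(|t|+|x|^2)^{-j/2},\qquad j\geq1 .
\end{equation}
By Eq.~\eqref{chart}, all space-time derivatives of $u_*$ of positive order are then bounded on $\{t<0,\ |x|\geq\delta\}$ for each $\delta>0$. So $u_*$ extends smoothly to $t=0$ for $x\neq0$.
\end{proof}

\section{Blowup from data of finite energy}

We keep the chart, the set $\mc K$ and the constant $\delta_0$ from the preceding proof. We use the following local theory \cite{DW01,McG07}. Let the target be a closed K\"ahler manifold and fix an integer $k_0>\frac d2+2$. Data $u_0\in H^\infty_p$ give rise to a unique smooth solution in $H_p^\infty$, which is continuous in time in every $H^k$. Its lifespan in both time directions is bounded below in terms of $\|\nabla u_0\|_{H^{k_0}}$. The same holds on flat tori. For $\Hy^2$ we apply this to a closed hyperbolic surface and lift the solution.

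\subsection{An approximate solution}

\begin{lemma}\label{Le:app}
There are $T_0\in(0,1]$ and a smooth map $u_{\rm ap}$ on $[-T_0,0)\times\R^d$, with values in the $\delta_0$-neighborhood of $\mc K$, such that the following holds.
\begin{itemize}
\item[i)] $u_{\rm ap}=u_*$ for $|x|\le2$, $u_{\rm ap}=0$ for $|x|\geq3$, and $u_{\rm ap}$ satisfies \eqref{symbol}.
\item[ii)] Let $\mathfrak e$ be the left-hand side of Eq.~\eqref{chart} for $z=u_{\rm ap}$. Then $\|\mathfrak e(t)\|_{H^k}\lesssim_{k,M}|t|^M$ for all $k,M$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, $\chi=1$ for $|x|\le2$ and $\chi=0$ for $|x|\geq3$. On $\R^d\setminus\{0\}$, Eq.~\eqref{chart} has a unique formal solution $\sum_ju^{(j)}(x)t^j/j!$ with $u^{(0)}=\chi u_*(0,\cdot)$. Its coefficients are differential expressions in $u^{(0)}$. Hence $u^{(j)}-\chi\,\partial_t^ju_*(0,\cdot)$ is supported in the annulus $2\le|x|\le3$, and it vanishes for $j=0$. By Borel's lemma, these functions are the time derivatives at $t=0$ of a smooth function $\psi(t,x)$ supported in the same annulus. Put $u_{\rm ap}=\chi u_*+\psi$. Then $\mathfrak e$ is supported in the annulus, is smooth up to $t=0$ and vanishes there to infinite order. Finally, $\chi u_*\in\mc K$ and $\psi=O(|t|)$.
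\end{proof}

\subsection{The energy estimate}
Let $\langle\cdot,\cdot\rangle_z$ be the Hermitian metric at the point $z$. For a solution $u=u_{\rm ap}+v$ we set
\[
E_k(t)=\sum_{|\mb j|\le k}|t|^{|\mb j|}\int\langle\partial^{\mb j}v,\partial^{\mb j}v\rangle_u\,dx .
\]

\begin{lemma}\label{Le:energy}
Let $u=u_{\rm ap}+v$ be a solution given by the local theory on a subinterval of $[-T_0,0)$, and assume that
\begin{equation}\label{boot}
\sum_{j=0}^2|t|^{j/2}\|\nabla^jv(t)\|_{L^\infty}\le\delta_0 .
\end{equation}
Then $|E_k'|\le C_k|t|^{-1}E_k+C_k\|\mathfrak e\|^2_{H^k}$ for all $k\geq2$, with $C_k$ independent of $v$.
\end{lemma}

\begin{proof}
Differentiating the weights produces $O(E_k/|t|)$. For the other terms we rescale parabolically so that $|t|=1$. Then all spatial derivatives of $u_{\rm ap}$ of positive order are bounded by \eqref{symbol}, and $\|v\|_{W^{2,\infty}}\le\delta_0$. So $\nabla u$, $\nabla^2u$ and, by the equation, $\partial_tu$ are bounded. By Lemma \ref{Le:tame} in the appendix, $w=\partial^{\mb j}v$ satisfies
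\[
\partial_tw=i\Big(\Delta w+2\sum_l\mc C(u)(\partial_lu,\partial_lw)+\mc R+\partial^{\mb j}\mathfrak e\Big),\qquad\|\mc R\|_{L^2}\lesssim_k\|v\|_{H^k}.
\]
The first two terms in the bracket equal $\sum_lD_lD_lw+O(|w|)$, where $D_lw=\partial_lw+\mc C(u)(\partial_lu,w)$. The connection $D$ is compatible with the Hermitian metric, and therefore
\[
\Re\int\langle iD_lD_lw,w\rangle_u\,dx=-\Re\Big(i\int\langle D_lw,D_lw\rangle_u\,dx\Big)=0 .
\]
It follows that $|\frac d{dt}\int\langle w,w\rangle_u\,dx|\lesssim_k\|v\|_{H^k}^2+\|\partial^{\mb j}\mathfrak e\|_{L^2}^2$. Undoing the scaling and using $|t|\le1$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Blowup}]
Let $t_n\to0^-$, and solve Eq.~\eqref{SM} backward in time with data $u_{\rm ap}(t_n)$ at $t=t_n$. Write the solution as $u_{\rm ap}+v_n$. As long as \eqref{boot} holds on $[t,t_n]$, Lemmas \ref{Le:app} and \ref{Le:energy} give, for all $M>C_k$,
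\[
E_k(t)\lesssim_{k,M}\int_{|t_n|}^{|t|}\Big(\frac{|t|}{t'}\Big)^{C_k}(t')^M\,dt'\lesssim|t|^{M+1}.
\]
Consequently,
\begin{equation}\label{flat}
\|v_n(t)\|_{H^k}\le C_{k,M}|t|^M\qquad\text{for all }k,M,
\end{equation}
with constants independent of $n$. By Sobolev embedding, \eqref{flat} with $k=k_0$ and $M=1$ improves \eqref{boot} to the bound $\delta_0/2$ for $|t|\le T$, where $T>0$ does not depend on $n$. By continuity and the local theory, $v_n$ therefore exists on $[-T,t_n]$ and satisfies \eqref{flat} there.

The equation also bounds the time derivatives of $v_n$ on compact subintervals of $[-T,0)$. So a subsequence converges in $C^\infty_{\rm loc}([-T,0)\times\R^d)$ to a function $v$ which obeys \eqref{flat}. Then $u=u_{\rm ap}+v$ solves Eq.~\eqref{SM} and lies in $H_p^\infty$, where $p$ is the origin of the chart. All spatial derivatives of $v$ are $O(|t|^M)$ for every $M$. Moreover, $u_{\rm ap}=u_*$ for $|x|\le2$, and $\nabla u_{\rm ap}$ is bounded for $|x|\geq2$. Since $R_s$ acts in the chart by rotations or translations, both limits in the theorem follow.

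The map $u_{\rm ap}$ is supported in $|x|\le3$, so the same proof works on $\R^d/(10\mathbb Z)^d$, and by scaling on $\mathbb T^d$.
\end{proof}

\appendix

\section{A tame estimate for the nonlinearity}

\begin{lemma}\label{Le:tame}
Put $\mc M(z)=\sum_l\mc C(z)(\partial_lz,\partial_lz)$. Let $a$ be a smooth map into the $\delta_0$-neighborhood of $\mc K$ whose derivatives of positive order are bounded. Let $u=a+v$ with $v\in H^\infty$ and $\|v\|_{W^{2,\infty}}\le\delta_0$. For $k\geq2$ and $|\mb j|\le k$,
\[
\Big\|\partial^{\mb j}\big(\mc M(u)-\mc M(a)\big)-2\sum_l\mc C(u)(\partial_lu,\partial_l\partial^{\mb j}v)\Big\|_{L^2}\le C\|v\|_{H^k},
\]
where $C$ depends only on $d$, $k$ and the bounds for $a$ and for the metric.
\end{lemma}

\begin{proof}
For $\mb j=0$ the expression is $O(|v|+|\nabla v|)$. Otherwise, $\partial^{\mb j}\mc M(z)$ is the sum of $2\sum_l\mc C(z)(\partial_lz,\partial_l\partial^{\mb j}z)$ and of multilinear terms with smooth coefficients, in which $z$ carries $|\mb j|+2$ derivatives in total and at most $|\mb j|$ on each factor. After subtracting, the expression to be estimated is bounded pointwise by a sum of nonempty products $\prod_i|\nabla^{k_i}v|$ with $k_i\le k$ and $\sum_ik_i\le k+2$.

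Factors with $k_i\le2$ are bounded. If at most one factor has $k_i>2$, the claim is immediate. If $q\geq2$ factors have $k_i>2$, they are derivatives of $\nabla^2v$ of total order $k'\le k-2$. By the H\"older and Gagliardo--Nirenberg inequalities, the $L^2$ norm of their product is at most $C\|\nabla^2v\|_{L^\infty}^{q-1}\|v\|_{H^{k'+2}}$.
\end{proof}

\end{document}
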